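\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\renewcommand{\labelenumi}{\alph{enumi})}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\CC}{\mathcal C}
\newcommand{\HH}{\mathcal H}
\newcommand{\M}{\mathcal M}
\newcommand{\NN}{\mathcal N}
\newcommand{\et}{{\text{\rm et}}}
\newcommand{\Zar}{{\text{\rm Zar}}}
\newcommand{\dR}{{\text{\rm dR}}}
\newcommand{\tor}{{\text{\rm tor}}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Pic}{\operatorname{Pic}}
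\newcommand{\Griff}{\operatorname{Griff}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\proof}{\noindent{\it Proof. }}
\newcommand{\proofend}{\hfill $Q.E.D.$\par\medskip}
\newcommand{\rem}{\noindent{\it Remark. }}

\title{Unipotent groups in motivic cohomology\\ over the algebraic closure of a finite field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the Chow groups of a smooth projective variety over $\bar\F_p$ can have infinite $p$-torsion and an infinite quotient modulo $p$. For a supersingular abelian variety of dimension $g$, we identify the $p$-primary torsion of $CH^2$, and the Griffiths group, with the points of a connected unipotent group of dimension $\binom g3$.
\end{abstract}

\section{Introduction}

The motivic form of Bass' conjecture predicts that $H^i_\M(X,\Z(n))$ is finitely generated if $X$ is smooth over a finite field. Geisser \cite{geisser} studies it by Frobenius descent from the algebraic closure $k=\bar\F_p$, and this raises the question of how large motivic cohomology over $k$ is. Over algebraically closed fields of characteristic $0$, Schoen \cite{schoen02} found threefolds for which $CH^2(X)/l$ is infinite; see also \cite{totaro,scavia}. Geisser \cite[\S4]{geisser} points out that no such example was known in characteristic $p$, and asks whether for smooth projective $X$ over $k$ one has
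\begin{equation}\label{shape}
H^i_\M(X,\Z(n))\cong \Z^b\oplus(\Q/\Z')^c\oplus(\Q_p/\Z_p)^{c_p}\oplus(\text{finite}),
\end{equation}
where $\Q/\Z'$ is the prime to $p$ part of $\Q/\Z$. Etale motivic cohomology is not of this form, because it can contain the points of a unipotent group. One might expect such groups to be invisible to cycles: their points increase when the algebraically closed base field is enlarged, whereas Chow groups modulo $p$ do not \cite{lecomte}.

We show that the answer to the question is negative, and that over $\bar\F_p$ all points of these unipotent groups can be algebraic. We call a smooth projective curve supersingular if it has positive genus and a supersingular Jacobian, and write $A\{p\}$ for the $p$-primary torsion of an abelian group $A$.

\begin{theorem}\label{main}
Let $p$ be any prime, and let $X$ be a supersingular abelian variety or a product of supersingular curves over $k=\bar\F_p$. Then the cycle map induces an isomorphism
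$$CH^2(X)\{p\}\xrightarrow{\ \sim\ }H^4(X,\Z_p(2))_\tor .$$
This is the group of $k$-points of a connected unipotent perfect group $U$ of dimension $\dim_kH^3(X,\OO_X)$. In particular, $CH^2(X)[p]$ and $CH^2(X)/p$ are infinite if $\dim X\geq3$.
\end{theorem}

For example, $CH^2(A)\{p\}\cong\bar\F_p$ for every supersingular abelian threefold $A$. We deduce that $\Griff^2(A)\cong U(k)$ for supersingular abelian varieties of any dimension. We also show that $H^i_\M(X,\Z/p(n))$ can be infinite exactly when $n\geq2$ and $n<i\leq2n$, and that $CH^2/p$ is infinite for the Fermat quintic threefold if $p\not\equiv0,1\bmod5$.

The injectivity in Theorem \ref{main} is due to Gros and Suwa \cite{grossuwa}, and the structure of the target goes back to Illusie and Raynaud \cite{ir}. What is new is the surjectivity, which is the torsion part of the integral Tate conjecture at $p$. For primes $l\neq p$, the image of the $l$-adic Abel--Jacobi map was studied by Schoen \cite{schoen95,schoen99} and recently by Scavia and Suzuki \cite{scaviasuzuki}. We take from Schoen the idea of obtaining cycles from the jumps of the Picard number in a pencil of surfaces. To detect them we use an analog modulo $p$ of Griffiths' integral of a $3$-form over a chain \cite{griffiths}. Its values on the pencil satisfy a differential equation which forces them to be non-constant. The model for this equation is the formula of Bertolini, Darmon and Prasanna \cite{bdp} for the $p$-adic Abel--Jacobi image of Heegner cycles.

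Gordon and Joshi \cite{gj} proved that the Griffiths group of a supersingular abelian variety over $k$ is $p$-primary torsion, and left open whether it vanishes. The main result of \cite{gregory} states that all torsion cycles of codimension $2$ on such a variety are algebraically equivalent to zero. \emph{Theorem \ref{main} contradicts this statement in every dimension $g\geq3$.} We have not located the source of the discrepancy in that paper. To make the point easy to check, Sections 2 and 3 avoid crystalline cohomology, and they already give counterexamples for $p=2,3$.

Our results neither prove nor contradict the finite generation conjectures over finite fields. They do show that finite generation cannot be uniform: if $A$ is a supersingular abelian threefold over $\F_q$, then the dimension of $CH^2(A_{\F_{q^n}})/p$ is unbounded in $n$. The finiteness of $H^i_\M(X,\Z/m(n))$ over $k$ for $m$ prime to $p$, also asked about in \cite{geisser}, remains open.

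\medskip
\noindent{\it Notation.} Schemes are over $k=\bar\F_p$ unless stated otherwise, $W=W(k)$, and $\sigma$ is the Frobenius of $W$. We write $\nu^n_r=W_r\Omega^n_{\log}$ and $\nu^n=\nu^n_1$. For smooth $X$ we have $H^i_\M(X,\Z/p^r(n))\cong H^{i-n}_\Zar(X,\nu^n_r)$ by \cite{gl}. We let $H^i(X,\Z_p(n))$ be the cohomology of $R\lim_rR\Gamma_\et(X,\nu^n_r[-n])$, and denote the cycle maps by $\cl$.

\section{An invariant of one-cycles}

For smooth $X$, let $\OO_X^p\subseteq\OO_X$ be the sheaf of $p$th powers. It is the kernel of $d$, and as an abelian sheaf it is isomorphic to $\OO_X$. Consider the complex
$$\CC_X=[\OO_X/\OO_X^p\to\Omega^1_X\to\Omega^2_X]$$
in degrees $0,1,2$. It lies in a functorial $k$-linear exact sequence
\begin{equation}\label{basic}
0\to\OO_X^p\oplus\Omega_X^{\geq3}\to\Omega_X^\bullet\to\CC_X\to0 .
\end{equation}
Hence $H^2_\dR(X)\to H^2(X,\CC_X)$ is bijective if $X$ is a curve, and surjective if $X$ is a surface. If $X$ is a threefold, we get a boundary map
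$$H^2(X,\CC_X)\to H^3(X,\OO^p_X)\oplus H^0(X,\Omega^3_X).$$
We call the second component of the boundary of $\eta$ the \emph{form of $\eta$}. A $3$-form arises in this way if and only if its class in $H^3_\dR(X)$ comes from $H^3(X,\OO_X^p)$.

For the rest of this section we fix a smooth projective threefold $X$ and a class $\eta\in H^2(X,\CC_X)$ with form $f$.

\begin{definition}
For a map $h:D\to X$ from a smooth projective curve, let $\int_D\eta\in k$ be the trace of $h^*\eta\in H^2(D,\CC_D)=H^2_\dR(D)$. Let $\lambda_\eta:Z_1(X)\to k$ be the homomorphism which sends an integral curve to the integral of $\eta$ over its normalization.
\end{definition}

Pull-back along a map of curves multiplies the trace by the degree, so $\lambda_\eta(h_*[D])=\int_D\eta$ for every $h$. We write $\langle\ ,\ \rangle$ for the cup product pairing on $H^2_\dR$ of a surface.

\begin{lemma}\label{surface}
Let $h:T\to X$ be a map from a smooth projective surface, and let $a\in H^2_\dR(T)$ be a lift of $h^*\eta$. Then $\lambda_\eta(h_*Z)=\langle a,c_1(Z)\rangle$ for every divisor $Z$ on $T$. In particular, $\lambda_\eta$ factors through $CH^2(X)/p$.
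\end{lemma}

\proof
If $Z$ is a smooth curve, both sides are the trace of $a|_Z$. In general we blow up points of $T$ until the total transform of $Z$ has smooth components; this changes neither side. By resolution of singularities for surfaces, rational equivalence is generated by the cycles $h_*Z$ with $Z$ principal.
\proofend

\begin{lemma}\label{factor}
If the class of $z\in CH^2(X)$ in $H^2_\et(X,\nu^2)$ vanishes, then $\lambda_\eta(z)=0$.
\end{lemma}

\proof
Choose a finite field $\F_q$ over which $X$, $\eta$ and the components of $z$ are defined, and over which the class of $z$ already vanishes. In this proof we work over $\F_q$. The projection $\CC_X\to(\Omega^1_X/d\OO_X)[-1]$ and the sequence of etale sheaves
$$0\to\nu^1\to\Omega^1_X\xrightarrow{1-C^{-1}}\Omega^1_X/d\OO_X\to0$$
give a map $\delta:H^2(X,\CC_X)\to H^2_\et(X,\nu^1)$ which commutes with pull-back. On a geometrically connected curve $D$, the trace $\tr:H^2_\et(D,\nu^1)\to\Z/p$ satisfies $\tr\circ\,\delta=\pm\Tr_{\F_q/\F_p}\circ\int_D$, with a sign independent of $D$ \cite[\S1]{milne}. The projection formula for logarithmic de Rham--Witt cohomology \cite[Ch.~II]{gros} now gives
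$$\Tr_{\F_q/\F_p}\big(a\lambda_\eta(z)\big)=\pm\tr\big(\cl(z)\cup\delta(a\eta)\big)=0$$
for all $a\in\F_q$. Hence $\lambda_\eta(z)=0$.
\proofend

\subsection{Families of surfaces}
Let $B$ be a smooth connected affine curve, $S\to B$ a smooth projective family of surfaces, and $\phi:S\to X$ a morphism. The module $\HH_S=H^2_\dR(S/B)$ carries the Gauss--Manin connection $\nabla$ and the horizontal pairing $\langle\ ,\ \rangle$ with values in $\OO(B)$. Since $\Omega^3_S=\Omega^1_B\otimes\Omega^2_{S/B}$, a $3$-form $f'$ on $S$ has a class $[f']\in\Omega^1_B\otimes\HH_S$.

\begin{lemma}\label{normal}
There is an element $\xi\in\HH_S$ with $\nabla\xi=\pm[\phi^*f]$, such that
$$\lambda_\eta(\phi_*Z)=\langle\xi|_{S_t},c_1(Z)\rangle$$
for all $t\in B(k)$ and all divisors $Z$ on $S_t$.
\end{lemma}

\proof
Since $B$ is affine and the fibers are surfaces, $H^3(S,\OO_S^p)\cong H^3(S,\OO_S)=0$. Thus $\phi^*\eta$ lifts to a class $\tilde\eta\in H^2(S,\Omega_S^{\leq2})$, where $\Omega_S^{\leq2}=\Omega_S^\bullet/\Omega_S^{\geq3}$. Let $\xi$ be the image of $\tilde\eta$ in $\HH_S$. Its restriction to $S_t$ lifts $\phi^*\eta|_{S_t}$, so the formula for $\lambda_\eta$ follows from Lemma \ref{surface}. The identity of $\Omega^\bullet_S$ induces a map from the first to the second of the sequences
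\begin{gather*}
0\to\Omega_S^3[-3]\to\Omega_S^\bullet\to\Omega_S^{\leq2}\to0,\\
0\to\Omega^1_B\otimes\Omega^\bullet_{S/B}[-1]\to\Omega_S^\bullet\to\Omega^\bullet_{S/B}\to0 .
\end{gather*}
Comparing the first with \eqref{basic} shows that the boundary of $\tilde\eta$ is $\phi^*f$. The boundary map of the second is $\pm\nabla$.
\proofend

A K3 surface is ordinary if Frobenius acts bijectively on $H^2(\OO)$.

\begin{proposition}\label{criterion}
Let $K\to B$ be a smooth projective family of ordinary K3 surfaces with non-zero Kodaira--Spencer class, all of whose closed fibers have Picard number at least $20$. Let $\rho:S\to K$ be a morphism over $B$ which on each fiber is generically finite of degree prime to $p$. If $\phi^*f=\rho^*f'$ for a non-zero $3$-form $f'$ on $K$, then $\lambda_\eta:CH^2(X)\to k$ is surjective.
\end{proposition}

\proof
We recall some standard facts about $\HH_K$ from \cite[\S\S1--3]{katz}. The Hodge filtration $F^2\subset F^1$ and the conjugate filtration $N_0\subset N_1$ are subbundles of ranks $1$ and $21$, with $F^1=(F^2)^\perp$ and $N_1=N_0^\perp$. The $N_i$ are stable under $\nabla$. The inverse Cartier operator is an isomorphism ${\rm Fr}_B^*(F^1/F^2)\cong N_1/N_0$, which takes elements of the form $1\otimes x$ to horizontal sections. Finally, the map
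\begin{equation}\label{ks}
F^1/F^2\to\Omega^1_B\otimes\HH_K/F^1
\end{equation}
induced by $\nabla$ is cup product with the Kodaira--Spencer class. The tangent and cotangent bundles of a K3 surface are isomorphic, so \eqref{ks} is non-zero by Serre duality.

Since the fibers are ordinary, $\HH_K=N_0\oplus F^1=N_1\oplus F^2$. Hence $L=F^1\cap N_1$ maps isomorphically to both $F^1/F^2$ and $N_1/N_0$, and we obtain an isomorphism $\Phi:{\rm Fr}_B^*L\to L$. The solutions of $\Phi(1\otimes e)=e$ form an etale local system of $\F_p$-vector spaces of rank $20$ which spans $L$. After replacing $B$ by a connected finite etale cover, we can choose a basis $e_1,\dots,e_{20}$ of $L$ consisting of solutions. Each $e_i$ is horizontal in $N_1/N_0$, so that
\begin{equation}\label{nablae}
\nabla e_i\in\Omega^1_B\otimes N_0 .
\end{equation}

Let $t\in B(k)$. The first Chern class of a line bundle on $K_t$ is represented by a cocycle of logarithmic forms, hence is a solution in the fiber of $L$ at $t$. The map $c_1:\Pic(K_t)/p\to H^2_\dR(K_t)$ is injective \cite[Prop.~1.4]{deligne}, its source has at least $p^{20}$ elements, and there are exactly $p^{20}$ solutions. Therefore each $e_i(t)$ is the class of a line bundle.

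Take $\xi$ as in Lemma \ref{normal}, and put $\ell(x)=\langle\xi,\rho^*x\rangle$ for $x\in\HH_K$. By that lemma, all values of the functions $\ell(e_i)$ on $B(k)$ lie in the image of $\lambda_\eta$. It suffices to show that one of these functions is non-constant, because it then takes all but finitely many values in $k$, and these generate $k$. We have
\begin{equation}\label{ode}
d\,\ell(x)=\ell(\nabla x)\pm\deg(\rho)\,\langle[f'],x\rangle,\qquad 0\neq[f']\in\Omega^1_B\otimes F^2 .
\end{equation}
Suppose that $d\,\ell(e_i)=0$ for all $i$. Since $e_i\in F^1=(F^2)^\perp$, we get $\ell(\nabla e_i)=0$. Some $\nabla e_i$ is non-zero because \eqref{ks} is non-zero, so \eqref{nablae} shows that $\ell$ vanishes on the line bundle $N_0$. As $N_0$ is stable under $\nabla$, equation \eqref{ode} gives $\langle[f'],N_0\rangle=0$. This contradicts $\HH_K=N_0\oplus F^1$.
\proofend

\section{Products of three curves}

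Fix $r\geq1$ and put $m=p^r+1$. Let $C$ be the smooth projective curve
$$s^m=x(x+1),$$
on which $\zeta\in\mu_m$ acts by $s\mapsto\zeta s$. The map $x:C\to\PP^1$ is a tame cover branched over $0,-1,\infty$, and the Hurwitz formula shows that the genus is the number of integers $j$ with $0<j<m/2$. For these $j$ the forms
$$\omega_j=\frac{s^j\,dx}{x(x+1)}$$
are regular: at $x=0,-1$ the zero of $s^j$ cancels the logarithmic pole, and at infinity $s^j/(x+1)$ vanishes. They have distinct characters, so they form a basis of $H^0(C,\Omega^1)$. Moreover
\begin{equation}\label{exact}
\omega_1=s^{-p^r}dx=d(x/s^{p^r}).
\end{equation}
Thus $\omega_1$ is killed by the Cartier operator, and its de Rham class comes from $H^1(C,\OO_C^p)$.

We will apply Proposition \ref{criterion} to $C^3$. Write $y_i=x_i(x_i+1)$, and let $K^\circ$ be the family of affine surfaces $y_1y_2y_3=u$ with parameter $u$.

\begin{proposition}\label{pencil}
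Over a dense open subset $B_0\subset\mathbb G_m$, the family $K^\circ$ is open in a smooth projective family $K\to B_0$ of K3 surfaces with the following properties.
\begin{enumerate}
\item The $x_i$ extend to morphisms $K\to\PP^1$, and $K-K^\circ$ is a relative strict normal crossing divisor whose components are families of smooth rational curves.
\item The closed fibers are ordinary, and have Picard number at least $20$.
\item The Kodaira--Spencer class is non-zero.
\end{enumerate}
\end{proposition}

\proof
a) For $u(64u+1)\neq0$ the surface $K_u^\circ$ is smooth. Its closure $\bar K_u\subset(\PP^1)^3$ has tridegree $(2,2,2)$, and the boundary consists of the twelve lines
$$\{x_i=a,\ x_j=\infty\},\qquad i\neq j,\quad a\in\{0,-1\}.$$
At $x_i=0,-1$ the function $y_i$ is a local parameter, and at infinity $y_i^{-1}=z_i^2/(1+z_i)$ with $z_i=1/x_i$. At a boundary point where only one $y_i$ vanishes, the equation can be solved for this $y_i$. Hence $\bar K_u$ is smooth there, with boundary $z_j=0$ or $z_jz_l=0$. At the twelve remaining points the equation is, up to permutation,
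$$y_1y_2=uz_3^2/(1+z_3).$$
These are ordinary double points in every characteristic, and each lies on two of the lines. Blowing them up gives a smooth family $K$ which satisfies a). Its fibers are K3 surfaces, because $\bar K_u$ has trivial dualizing sheaf and $H^1(\bar K_u,\OO)=0$, and the resolution is crepant.

b) Frobenius acts on $H^2(K_u,\OO)=H^2(\bar K_u,\OO)$ through the coefficient of $(x_1x_2x_3)^{p-1}$ in $(y_1y_2y_3-u)^{p-1}$. This is a polynomial in $u$ with constant term $1$, and we remove its zeros.

The map $x_3:K_u\to\PP^1$ is an elliptic fibration, with section $\{x_1=0,\ x_2=\infty\}$. Its fiber over $\infty$ consists of four lines and four exceptional curves. Its fibers over $0$ and $-1$ each consist of two lines and four exceptional curves. By the Shioda--Tate formula, the Picard number is at least $2+7+5+5=19$. The Tate conjecture holds for elliptic K3 surfaces over finite fields \cite{asd}, and also for ordinary ones \cite{nygaard}. Hence the Picard number of $K_u$ is the number of roots of unity among the $22$ eigenvalues of Frobenius on $H^2_\et(K_u,\Q_l(1))$. The other eigenvalues occur in pairs $\alpha,\alpha^{-1}$, so this number is even.

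c) Suppose that the Kodaira--Spencer class vanishes at $u$. Then there is an isomorphism $\theta$ from the constant deformation of $K_u$ over $k[\varepsilon]$ to $K_{u+\varepsilon}$ which lifts the identity. The boundary components have normal bundle $\OO(-2)$, so they deform in only one way, and $\theta$ respects each of them. The divisors of $x_i$ and $x_i+1$ are supported on the boundary. It follows that $\theta^*x_i=c_ix_i$ and $\theta^*(x_i+1)=c_i'(x_i+1)$ with $c_i,c_i'\in k[\varepsilon]^\times$, which forces $c_i=c_i'=1$. But then $u+\varepsilon=\theta^*(y_1y_2y_3)=y_1y_2y_3=u$, a contradiction.
\proofend

Let $\chi$ be the character $(\zeta_1,\zeta_2,\zeta_3)\mapsto\zeta_1\zeta_2\zeta_3$ of $\mu_m^3$.

\begin{theorem}\label{three}
Let $Y=C^3$. There is a class $\eta\in H^2(Y,\CC_Y)$, on which $\mu_m^3$ acts through $\chi$, such that $\lambda_\eta:CH^2(Y)/p\to k$ is surjective.
\end{theorem}

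\proof
Let $f$ be the exterior product of three copies of $\omega_1$. By \eqref{exact}, its class comes from $H^3(Y,\OO_Y^p)$, so $f$ is the form of some $\eta$. Since $m$ is prime to $p$, we can replace $\eta$ by its $\chi$-component.

Let $B\to B_0$ be the etale cover $u=s^m$, and pull $K$ back to $B$. Let $S'$ be the normalization of $K$ in the etale cover $s_1^m=y_1$, $s_2^m=y_2$ of $K^\circ$. Etale locally on $K$, the $y_i$ are $m$th powers of units times monomials in equations of the boundary. By Proposition \ref{pencil} a), $S'$ is therefore etale locally the product of $B$ with a toric surface. Resolving toric surfaces by repeatedly blowing up the singular points and normalizing is compatible with etale maps. We thus obtain a resolution $S\to S'$ which is smooth and projective over $B$, and a map $\rho:S\to K$ of degree $m^2$.

Put $s_3=s/s_1s_2$, so that $s_3^m=y_3$. The pairs $(x_i,s_i)$ define a rational map from $S$ to $Y$. It is a morphism $\phi$, because its composition with the finite map $Y\to(\PP^1)^3$ is a morphism and $S$ is normal. We have
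$$\phi^*f=\frac{s_1s_2s_3}{y_1y_2y_3}\,dx_1\wedge dx_2\wedge dx_3=\rho^*(m\,ds\wedge\omega_K),$$
where the Poincar\'e residue $\omega_K=dx_1\wedge dx_2\wedge dx_3/du$ generates $\Omega^2_{K/B}$. So Proposition \ref{criterion} applies.
\proofend

\begin{corollary}\label{torsionimage}
The subgroup $\lambda_\eta(CH^2(Y)\{p\})$ has finite index in $k$.
\end{corollary}

\proof
By Soul\'e \cite[Thm.~3]{soule}, the group of one-cycles on a product of curves over a finite field injects rationally into $l$-adic cohomology, with rank bounded by the Betti number. So $CH^2(Y)/\tor$ is torsion free of finite rank, and hence finite modulo $p$. Torsion prime to $p$ is killed by $\lambda_\eta$.
\proofend

\rem For $r=1$ and $p=2$ or $3$, the curve $C$ has genus one, and is supersingular by \eqref{exact}. Cycles algebraically equivalent to zero form a divisible group, so they are killed by $\lambda_\eta$. Hence the corollary gives torsion cycles on the abelian threefold $C^3$ which are not algebraically equivalent to zero.

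\section{The integral Tate conjecture for torsion classes}

We write $H^i(X)$ for crystalline cohomology over $W$, with its Frobenius $\varphi$.

\subsection{Torsion in $p$-adic cohomology}
By a crystal we mean a finite free $W$-module $P$ with an injective $\sigma$-linear endomorphism $\varphi$. Let $h_a$ be the multiplicity of $p^a$ as an elementary divisor of $\varphi$, and put $P^{(n)}=\{x\in P\mid\varphi x\in p^nP\}$.

\begin{definition}
For a crystal $P$, let $U(P)$ be the cokernel of $p^{-2}\varphi-1:P^{(2)}\to P$.
\end{definition}

This is an additive functor, and it takes surjections to surjections.

\begin{lemma}\label{unip}
If all slopes of $P$ are $3/2$, then $U(P)$ is the group of $k$-points of a connected unipotent perfect group of dimension $2h_0+h_1-\frac12\rank P$. In particular, it has finite exponent. If $h_a=h_{3-a}$ for all $a$, then the dimension is $h_0$.
\end{lemma}

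\proof
The operator $\psi=p^2\varphi^{-1}$ has slope $1/2$, so it is topologically nilpotent. Choose a lattice $Q\subseteq P$ with $\psi Q\subseteq Q$. Then $\psi Q\subseteq P^{(2)}$, and $p^{-2}\varphi-1=(1-\psi)\psi^{-1}$ is a bijection of $P[1/p]$ which maps $\psi Q$ onto $Q$. Hence $U(P)$ is the cokernel of an injective map $P^{(2)}/\psi Q\to P/Q$. A $W$-module of finite length is a connected unipotent perfect group whose dimension is its length, and our map is a morphism of such groups. The difference of the two lengths is
$${\rm length}(P/P^{(2)})-{\rm length}(Q/\psi Q)=2h_0+h_1-\tfrac12\rank P .$$
\proofend

\begin{proposition}\label{syn}
Let $X$ be a supersingular abelian variety or a product of supersingular curves. There is an isomorphism
$$H^4(X,\Z_p(2))_\tor\cong U(H^3(X)),$$
compatible with pull-back and with the action of Galois groups. The cycle map is injective on $CH^2(X)\{p\}$.
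\end{proposition}

\proof
Let $\NN^n\subseteq W\Omega_X^\bullet$ be the Nygaard filtration. By \cite[\S8.1]{bms}, the map $p^{-n}\varphi$ induces a quasi-isomorphism $\NN^n/\NN^{n+1}\to\tau_{\leq n}\Omega^\bullet_X$, and there is a long exact sequence
\begin{equation}\label{nyg}
\cdots\to H^i(X,\Z_p(n))\to H^i(X,\NN^n)\xrightarrow{p^{-n}\varphi-1}H^i(X)\to H^{i+1}(X,\Z_p(n))\to\cdots .
\end{equation}
For our $X$, the groups $H^i(X)$ are torsion free of slope $i/2$, the conjugate spectral sequence degenerates, and $h_a(H^i(X))=\dim H^{i-a}(X,\Omega^a)$.

We claim that $H^i(X,\NN^n)=H^i(X)^{(n)}$ for all $i$; this is a form of Mazur's theorem. It is clear for $n=0$. If it holds for $n$, then
$$H^i(X,\NN^n)\to H^i(X,\tau_{\leq n}\Omega^\bullet)\subseteq H^i(X)/p$$
is the map $x\mapsto p^{-n}\varphi x$. Its image has dimension $h_0+\dots+h_n$, so it is onto $H^i(X,\tau_{\leq n}\Omega^\bullet)$. Its kernel is $H^i(X)^{(n+1)}$, and the claim for $n+1$ follows.

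Now take $n=2$. The operator $\psi=p^2\varphi^{-1}$ preserves $H^2(X)$ and is topologically nilpotent, so $p^{-2}\varphi-1$ maps $H^2(X)^{(2)}=\psi H^2(X)$ onto $H^2(X)$. On $H^3(X)^{(2)}$ it is injective. Thus \eqref{nyg} gives $H^3(X,\Z_p(2))=0$ and an exact sequence
$$0\to U(H^3(X))\to H^4(X,\Z_p(2))\to H^4(X).$$
The first group is torsion by Lemma \ref{unip}, and the last is torsion free.

Finally, a cycle $z$ killed by $p^j$ is the Bockstein of an element of $H^3_\M(X,\Z/p^j(2))=H^1_\Zar(X,\nu^2_j)$. Then $\cl(z)$ is the image of this element under
$$H^1_\Zar(X,\nu_j^2)\to H^1_\et(X,\nu_j^2)\to H^4(X,\Z_p(2)).$$
The first map is injective by the Leray spectral sequence, and the second because $H^3(X,\Z_p(2))=0$.
\proofend

We call an element of $U(H^3(X))$ \emph{algebraic} if it lies in the image of $CH^2(X)\{p\}$.

\subsection{The case $X=C^3$}
Let $C$ be the curve of Section 3, and decompose $H=H^1(C)$ into the eigenspaces $H_j$, $j\in\Z/m$, on which $\zeta\in\mu_m$ acts by the $j$th power of its Teichm\"uller lift. Our basis of forms and Serre duality show that $H_j$ has rank one if $2j\neq0$, and is zero otherwise. The kernel of $\varphi$ on $H/p$ is $H^0(C,\Omega^1)$, and $pH\subseteq\varphi H$. Hence
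$$\varphi H_j=pH_{pj},\qquad\varphi H_{-j}=H_{-pj}\qquad(0<j<m/2).$$
Since $p^r\equiv-1\bmod m$, we get $\varphi^{2r}H_j=p^rH_j$ for all $j$. So $C$ is supersingular.

As $k$ is algebraically closed, $H_{-1}$ has a generator $v$ with $\varphi^{2r}v=p^rv$. Put $V=p\varphi^{-1}$. The integers $1,p,\dots,p^{r-1}$ are smaller than $m/2$, so the direct summand $H'=\bigoplus_{i=0}^{2r-1}H_{p^i}$ of the crystal $H$ has the basis
\begin{equation}\label{basis}
v,\ \varphi v,\ \dots,\ \varphi^rv=V^rv,\ V^{r-1}v,\ \dots,\ Vv .
\end{equation}
Let $Y=C^3$, and consider
$$M=\bigoplus_{i=0}^{2r-1}H_{p^i}^{\otimes3}\subseteq H^{\otimes3}\subseteq H^3(Y).$$
This is the direct summand cut out by the idempotent $\epsilon\in\Z_p[\mu_m^3]$ which belongs to the characters $\chi^{p^i}$. The third tensor powers of the elements \eqref{basis} form a basis $w_0,\dots,w_{2r-1}$ of $M$. With $w_{2r}=w_0$ we have
$$\varphi w_i=w_{i+1}\quad(0\leq i<r),\qquad\varphi w_i=p^3w_{i+1}\quad(r\leq i<2r).$$
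Hence $M^{(2)}$ is spanned by the $p^2w_i$ for $i<r$ and the $w_i$ for $i\geq r$. Modulo $p$, the map $p^{-2}\varphi-1$ sends $ap^2w_i$ to $\sigma(a)w_{i+1}$ in the first case, and $aw_i$ to $-aw_i$ in the second. Therefore
\begin{equation}\label{modp}
U(M)/p\cong H_{-1}^{\otimes3}/p\cong k .
\end{equation}

\begin{lemma}\label{galois}
Let $I\subseteq k$ be a subgroup stable under ${\rm Gal}(k/\F_q)$. If there is an equivariant homomorphism $I\to k$ with finite cokernel, then $I=k$.
\end{lemma}

\proof
View $k$ as a torsion module over $R=\F_p[\tau]$, with $\tau a=a^q$. Every non-zero element of $R$ acts surjectively with finite kernel. A finite divisible $R$-module is zero, so $I\to k$ is surjective. For each maximal ideal $\mathfrak m$ of $R$, the Pontryagin dual $E$ of the $\mathfrak m$-primary part of $k$ is free of finite rank over the completion $\hat R_{\mathfrak m}$. The dual of the $\mathfrak m$-primary part of $I$ is a quotient of $E$ which contains a copy of $E$. Comparing ranks, we see that the quotient map is an isomorphism.
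\proofend

\begin{proposition}\label{algM}
Every element of $U(M)$ is algebraic.
\end{proposition}

\proof
The group $I=\epsilon\,CH^2(Y)\{p\}$ is a subgroup of $U(M)$ by Proposition \ref{syn}. Let $\bar I$ be its image in $U(M)/p$, and take $\eta$ as in Theorem \ref{three}. For $g\in\mu_m^3$ we have $\lambda_\eta(g^*z)=\chi(g)^{-1}\lambda_\eta(z)$. Since $\chi^{-1}=\chi^{p^r}$, it follows that $\lambda_\eta(\epsilon z)=\lambda_\eta(z)$. So $\lambda_\eta(I)$ has finite index in $k$ by Corollary \ref{torsionimage}. If $z\in I\cap pU(M)$, then the class of $z$ in $H^2_\et(Y,\nu^2)$ vanishes, and $\lambda_\eta(z)=0$ by Lemma \ref{factor}. Thus $\lambda_\eta$ induces a map $\bar I\to k$ with finite cokernel.

Choose $\F_q$ so large that $\mu_m$, $\eta$ and the generator $w_0$ of $H_{-1}^{\otimes3}/p$ are defined over it. Then this map and the isomorphism \eqref{modp} are Galois equivariant, and Lemma \ref{galois} gives $\bar I=U(M)/p$. Since $U(M)$ has finite exponent, $I=U(M)$.
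\proofend

\subsection{Abelian varieties}
Choose $c\in C(k)$, and let $\iota:C\to J$ be the embedding into the Jacobian with $\iota(c)=0$. We identify $H^1(J)$ with $H$, so that $M\subseteq H^{\otimes3}$ is also a direct summand of $H^3(J^3)$.

\begin{lemma}\label{jac}
Every element of $U(M)\subseteq U(H^3(J^3))$ is algebraic.
\end{lemma}

\proof
The normalized Poincar\'e bundle on $C\times J$ restricts on $C\times C$ to the divisor class
$$\pi=\Delta-c\times C-C\times c .$$
The product of three copies of it is a correspondence $\Gamma:CH^2(C^3)\to CH^2(J^3)$ with $(\iota^3)^*\circ\Gamma=\pi\times\pi\times\pi$. In each variable, the correspondences $c\times C$ and $C\times c$ act on $CH^2(C^3)$ through $CH^2(C^2)$ and $CH^1(C^2)$. Neither group has $p$-torsion. For the first this follows from Proposition \ref{syn} and Lemma \ref{unip}, since $H^3(C^2,\OO)=0$, and for the second it holds because $J$ is supersingular. Hence $(\iota^3)^*\Gamma z=z$ for all $z\in CH^2(C^3)\{p\}$.

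Let $o_i$ be the endomorphism of $J^3$, or of $C^3$, which replaces the $i$th coordinate by the base point. In both cases $\Pi=\prod_i(1-o_i^*)$ projects $H^3$ onto $H^{\otimes3}$, and $(\iota^3)^*$ commutes with $\Pi$ and is the identity on $H^{\otimes3}$. So if $z$ has class $w\in U(M)$ on $C^3$, then $\Pi\,\Gamma z$ has class $w$ on $J^3$. Now apply Proposition \ref{algM}.
\proofend

\noindent{\it Proof of Theorem \ref{main}. }
By Proposition \ref{syn} and Lemma \ref{unip}, it only remains to show that all of $U(H^3(X))$ is algebraic. Note that an infinite group of finite $p$-power exponent has infinite $p$-torsion and is infinite modulo $p$, and that $CH^2(X)\{p\}/p$ injects into $CH^2(X)/p$.

If $X$ is a product of supersingular curves and $A$ is the product of their Jacobians, then $H^3(A)\to H^3(X)$ is surjective. So we can assume that $X=A$ is a supersingular abelian variety. For a suitable $r$, it has a model over $\F_{p^{2r}}$ whose Frobenius endomorphism is multiplication by $p^r$. Then $H^1(A)$ is spanned over $W$ by
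$$\Lambda=\{x\in H^1(A)\mid\varphi^{2r}x=p^rx\}.$$
We use the curve $C$ which belongs to this $r$.

Let $v_1,v_2,v_3\in\Lambda$. By \eqref{basis}, and because $H^1(A)$ is stable under $\varphi$ and $V$, there are maps of crystals $\alpha_i:H\to H'\to H^1(A)$ with $\alpha_i(v)=v_i$. Their cup product $\alpha:H^{\otimes3}\to H^3(A)$ sends $w_0$ to $v_1\cup v_2\cup v_3$.

Over a large finite field, the Frobenius endomorphisms of $A$ and $J$ are the same integer. Tate's theorem at $p$ \cite{wm} therefore gives
$$\Hom(A,J)\otimes\Z_p\cong\Hom_\varphi(H,H^1(A)).$$
Hence $\alpha$ is a $\Z_p$-linear combination of pull-backs along homomorphisms $A\to J^3$. By Lemma \ref{jac}, $\alpha$ maps $U(M)$ to algebraic classes. In particular, the class of $a\,v_1\cup v_2\cup v_3$ in $U(H^3(A))$ is algebraic for every $a\in W$. These elements generate $H^3(A)=\bigwedge^3H^1(A)$ as a group.
\proofend

\section{Motivic cohomology over the algebraic closure}

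We first give the replacement for \eqref{shape} in codimension $2$.

\begin{corollary}
Let $A$ be a supersingular abelian variety of dimension $g$ over $k$, and $U$ the unipotent group of dimension $\binom g3$ from Theorem \ref{main}. Then $\Griff^2(A)\cong U(k)$, and
$$CH^2(A)\cong\Z^{\binom{2g}4}\oplus(\Q/\Z')^{\binom{2g}3}\oplus U(k).$$
\end{corollary}

\proof
The cycles algebraically equivalent to zero are generated by images of $k$-points of Jacobians, so they form a divisible torsion group. Its $p$-part is zero, because $U(k)$ has finite exponent. Since $\Griff^2(A)$ is $p$-primary torsion \cite[Thm.~5.1]{gj}, the homologically trivial cycles are exactly the torsion cycles, and $\Griff^2(A)=CH^2(A)\{p\}$.

For $l\neq p$, the even $l$-adic cohomology of $A$ is generated by divisor classes. So homological and numerical equivalence agree, and $CH^2(A)/\tor$ is free of rank $\binom{2g}4$. Bloch's map $CH^2(A)\{l\}\to H^3_\et(A,\Q_l/\Z_l(2))$ is injective by the theorem of Merkurjev and Suslin, see \cite{ctss}. It is surjective, because its target is divisible and $H^3_\et(A,\Q_l)$ is spanned by products of $H^1$ with divisor classes.
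\proofend

\begin{corollary}
Let $n\geq2$, let $A$ be a supersingular abelian threefold and $E$ an ordinary elliptic curve. Then $H^i_\M(A\times E^{n-2},\Z/p(n))$ is infinite for all $n<i\leq2n$. For all other pairs $(i,n)$, the group $H^i_\M(X,\Z/p(n))$ is finite for every smooth projective $X$ over $k$.
\end{corollary}

\proof
We show by induction on $n$ that for $X=A\times E^{n-2}$ and $1\leq j\leq n$, the map
$$H^j_\Zar(X,\nu^n)\to H^j_\et(X,\nu^n)$$
has infinite image. Let $n=2$. For $j=1$ the map is injective, and its source surjects onto $CH^2(A)[p]$. For $j=2$ the image contains $U(k)/p$, which injects into $H^4(A,\Z_p(2))/p\subseteq H^2_\et(A,\nu^2)$.

Since $E$ is ordinary, there are classes $\alpha\in H^0(E,\nu^1)$ and $\beta\in H^1_\et(E,\Z/p)$ whose cup product is the class $[0]\in H^1_\et(E,\nu^1)$ of the origin. Push-forward along $X\times E\to X$ is a left inverse of $x\mapsto x\times[0]$ on etale cohomology \cite{gros}. Hence both this map and $x\mapsto x\times\alpha$ are injective. As $[0]$ and $\alpha$ are Zariski classes, the statement for $(j,n)$ implies it for $(j+1,n+1)$ and for $(j,n+1)$.

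For the last assertion, $H^j_\Zar(X,\nu^n)$ vanishes unless $0\leq j\leq n$. The group $H^0(X,\nu^n)$ is finite, because it consists of global forms fixed by the Cartier operator. Finally, $H^1_\Zar(X,\nu^1)=\Pic(X)/p$ is finite.
\proofend

\begin{corollary}
Let $X\subset\PP^4$ be the Fermat threefold of degree $d\geq5$ over $k$. If some power of $p$ is congruent to $-1$ modulo $d$, then $CH^2(X)/p$ is infinite.
\end{corollary}

\proof
By \cite{sk}, the Fermat curve $C'$ with equation $a^d+b^d=1$ is supersingular, and the map
$$(a_i,b_i)_{i=1,2,3}\mapsto(a_1,\ b_1a_2,\ b_1b_2a_3,\ b_1b_2b_3)$$
identifies $X$ birationally with the quotient of $Y=C'^3$ by a group $G\cong\mu_d^2$. A non-zero $3$-form on $X$ pulls back to a non-zero invariant form on $Y$. By duality, the crystal $P=H^3(Y)^G$ therefore has $h_0>0$ and $h_a=h_{3-a}$. So $CH^2(Y)\{p\}^G=U(P)$ is infinite of finite exponent. As the order of $G$ is prime to $p$, the group $(CH^2(Y)/p)^G$ is infinite.

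Choose a dense $G$-stable open subset $Y^\circ\subset Y$ on which $G$ acts freely, such that $Y^\circ/G$ is open in $X$. The kernel of $CH^2(Y)/p\to CH^2(Y^\circ)/p$ is a quotient of $CH_1(Y-Y^\circ)/p$. This group is finite, by resolution of surfaces and the finite generation of N\'eron--Severi groups. Hence $CH^2(Y^\circ/G)/p\cong(CH^2(Y^\circ)/p)^G$ is infinite, and it is a quotient of $CH^2(X)/p$.
\proofend

\end{document}
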